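\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\cZ{{\mathcal Z}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\pH{{}^pH}
\def\red{{\rm red}}
\def\ord{\operatorname{ord}}
\def\e{\varepsilon}
\def\head#1{\bigskip\noindent{\bf #1}}
\def\pf{\medskip\noindent{\em Proof.} }

\title{Refined Counts of Curves on Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

When M-theory is compactified on a Calabi-Yau threefold $X$, membranes wrapped on curves give particles labelled by a homology class and two spins \cite{GV}. Their multiplicities should be visible in the cohomology of a moduli space of sheaves supported on curves. These multiplicities jump as the complex structure varies. Only an alternating sum over one of the spins, which yields the Gopakumar-Vafa invariants, is expected to stay constant; see \cite[\S 2.2]{HKKW}.

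The simplest mathematical question of this kind is how to count a family of rational curves. Katz \cite{K1} attached to an unobstructed family $Z$ its {\em equivalence} $e(Z)$, the top Chern class of its obstruction bundle. He announced that if $X$ deforms so as to leave finitely many curves, then exactly $e(Z)$ of them tend to members of $Z$. Virtual classes \cite{BF,Th,K2} have since removed both hypotheses, and Behrend \cite{B} expressed the conserved number as a weighted Euler characteristic of $Z$.

That number is the Euler characteristic of a perverse sheaf $P$ of vanishing cycles \cite{BBDJS,KL}. Building on \cite{HST,KL}, Maulik and Toda \cite{MT} used $P$ to define Gopakumar-Vafa invariants $n_{g,\beta}$ in every genus. They showed that the earlier definitions are not deformation invariant, and noted that they knew no general mechanism for the invariance of their own. To my knowledge this has remained open for $g>0$. The closest results I know are the construction of relative versions of $P$ for exact symplectic forms \cite{KKPS}, and the comparison theorems of \cite{Sh}, which treat smooth moduli spaces and explicit examples and otherwise assume a finite model.

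The purpose of this note is to replace $e(Z)$ by an array of nonnegative integers $e^{i,j}(Z)$, with one index for each spin, and to prove that {\em every entry is conserved under every deformation of $X$}. Here $Z$ is any connected component of the moduli space. It may be singular, reducible or nonreduced, its curves may have any genus, and they need not become finite in number. The $e^{i,j}$ are dimensions of cohomology groups twisted by a general character of $H_3(X,{\mathbb Z})$, and the twist removes the jumping. The alternating sum over both indices gives the theorem of Katz and its extension by virtual classes. The alternating sum over $j$ alone gives the deformation invariance of the Maulik-Toda invariants of projective Calabi-Yau threefolds, in all genera and all curve classes, wherever they are defined. I do not compare them with Gromov-Witten invariants.

Several ideas are borrowed. Twisting by a general character goes back to Novikov and to Green and Lazarsfeld \cite{GL}. The gluing in Section 1 adapts \cite{J,BBDJS,KL} to families, as \cite{KKPS} does in the algebraic setting. Section 2 draws on the trees of Puiseux series of Kuo and Lu \cite{KuL}, on Sabbah's vanishing cycles over a blown-up base \cite{Sa}, and on Yomdin's estimates for near-critical values \cite{Y}.

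\section{Moduli Spaces, Periods, Potentials}

A Calabi-Yau threefold is here a smooth complex projective threefold with trivial canonical bundle. Constructible sheaves have complex coefficients. For a holomorphic function $h$, $\psi_h$ denotes nearby cycles and $\phi_hF$ is the fiber of $F|_{h=0}\to\psi_hF$. Thus $\phi_h$ and $\psi_h[-1]$ preserve perverse sheaves, and both commute with proper direct images \cite{KS}. A continuous map of reduced spaces with analytic graph will be treated as holomorphic, since seminormalization does not affect constructible sheaves.

Let $M(X)$ be the moduli scheme of stable one-dimensional sheaves $F$ on $X$ with $\chi(F)=1$. Its connected components are projective. A smooth rational curve $C$ is represented by $\O_C$, and near such a point $M(X)$ is the Hilbert scheme. Let $\pi$ be the map to the Chow variety which takes a sheaf to its support cycle.

Let $Z$ be a finite union of connected components of $M(X)$. It is a d-critical scheme \cite{PTVV,BBJ,J}. An {\em orientation} of $Z$ is a square root of its virtual canonical bundle; orientations exist by \cite{JU}. Each one determines a perverse sheaf $P$ on $Z$, which is locally $\phi_f\C[n]$ when $Z$ is written as the critical locus of a function $f$ of $n$ variables \cite[Thm.\ 6.9]{BBDJS}.

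A loop in the Chow variety sweeps out a 3-cycle in $X$, its {\em tube}. So a character $\lambda:H_3(X,{\mathbb Z})/{\rm torsion}\to\C^*$ defines a rank one local system $L_\lambda$ on the Chow variety.

\head{Definition.} The {\em refined equivalences} of an oriented $Z$ are
$$e^{i,j}(Z)=\dim H^j\bigl(\pi(Z),\ \pH^i(R\pi_*P)\otimes L_\lambda\bigr),\qquad \lambda\mbox{ general}.$$

\medskip
Twisting does not change Euler characteristics, so
\begin{equation}\label{sum}
\sum_j(-1)^je^{i,j}(Z)=\chi\bigl(\pH^iR\pi_*P\bigr),\qquad
\sum_{i,j}(-1)^{i+j}e^{i,j}(Z)=\chi(Z,P).
\end{equation}

Suppose that the cycles in $\pi(Z)$ are homologous. Subtracting a fixed cycle gives an Abel-Jacobi map $a:\pi(Z)\to J$ to the intermediate Jacobian. On first homology $a$ is the tube map to $H_1(J,{\mathbb Z})=H_3(X,{\mathbb Z})/{\rm torsion}$, so $L_\lambda$ is pulled back from $J$. A perverse sheaf on a compact complex torus, twisted by a general rank one local system, has cohomology only in degree zero \cite{BSS}. The projection formula and the perverse Leray spectral sequence therefore give
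\begin{equation}\label{euler}
e^{i,j}(Z)=\chi(J,\cH P),\qquad\mbox{where }\ \cH=\pH^j\,Ra_*\,\pH^i\,R\pi_*.
\end{equation}
The indices $i,j$ in $\cH$ will be fixed throughout.

\bigskip\noindent
{\em Examples:}
\begin{enumerate}
\item Let $Z$ be smooth of dimension $k$ and parametrize smooth rational curves. With the orientation $K_Z$ one has $P=\C[k]$. Since $\pi$ is injective, $e^{i,j}=0$ for $i\ne0$, and $e^{0,j}=\dim H^{k+j}(Z,L_\lambda)$. By Serre duality the obstruction bundle is $\Omega^1_Z$. So Katz's number is $e(Z)=(-1)^k\chi(Z)=\sum(-1)^je^{0,j}$.

\item Let $Z$ be the genus $g$ curve of fibers of a smooth $\P^1$-bundle embedded in $X$. The untwisted Betti numbers are $1,2g,1$, and they jump when the family is replaced by $2g-2$ rigid curves. The surface has degree $-2$ on a fiber, so the tube map multiplies intersection numbers by $\pm2$ and is injective. Hence for $g\ge1$, $e^{0,0}=2g-2$ and the other entries vanish. For $g=0$ the nonzero entries are $e^{0,\pm1}=1$.
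\end{enumerate}

\bigskip
Now let ${\mathcal X}\to S$ be a smooth projective family of Calabi-Yau threefolds over a smooth algebraic curve. Let $\Delta\subset S$ be a disc with coordinate $t$, with $X_0=X$, and let $\Omega_t$ be a relative volume form. The disc will be shrunk without comment. Fix an oriented connected component $Z$ of $M(X)$. It is the central fiber of a connected component $\cZ$ of the relative moduli space over $\Delta$. The map $\cZ\to\Delta$ is projective, and $Z\subset\cZ$ is a homotopy equivalence. The fiber $Z_t$, which may be empty, consists of the sheaves on $X_t$ which approach $Z$.

A base change $t\mapsto t^m$ does not change the set of fibers. So it may be assumed that $\cZ\to\Delta$ has a section, unless $\cZ_\red$ lies over $0$. In either case $a$ extends to a holomorphic map from $\pi(\cZ)$ to the family of intermediate Jacobians. (It is holomorphic on a resolution by \cite{Gr}, hence continuous with analytic graph.)

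\head{Definition.} A {\em chart} $(U,W)$ consists of a manifold $U$ smooth over $\Delta$, a closed embedding of an open subset of $\cZ$ in $U$ over $\Delta$, and a holomorphic function $W$ whose derivatives along the fibers of $U\to\Delta$ generate the ideal $I$ of $\cZ$.

\bigskip
For two charts, write $W\equiv W'$ if near each common point of $\cZ$ one has $W'\circ h-W\in I^2$, where $h:U\to U'$ is a local map over $\Delta$ extending the identity of $\cZ$. The choice of $h$ does not matter. The first lemma says that $\cZ$ has a multivalued potential whose periods come from $J$.

\head{Lemma 1.} {\em There are a finite open cover $\{J_k\}$ of $J$, a \v Cech cocycle $\varpi_{kl}$ on it with values in the group $\O(\Delta)$, and charts $(U_\mu,W_\mu)$ covering $Z$, such that $a\pi(Z\cap U_\mu)$ lies in some $J_{k(\mu)}$ and
$$W_\mu\equiv W_\nu+\varpi_{k(\mu)k(\nu)}(t).$$
These charts restrict to charts of the d-critical structure of each $Z_t$, up to locally constant functions.}

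\pf Embed $\cZ$ in $\P^N\times\Delta$ with ideal $I$. Let $\hat\Omega^\bullet$ be the holomorphic de Rham complex relative to $\Delta$, completed along $\cZ$, and put $F^p\hat\Omega^q=I^{\max(p-q,0)}\hat\Omega^q$. The Hodge-completed derived de Rham complex has a natural filtered map to $\hat\Omega^\bullet$ \cite[\S4]{Bh}.

The relative derived moduli stack has a $(-1)$-shifted symplectic form, obtained by integrating the second Chern character of the universal sheaf against $\Omega_t$ \cite[Thms.\ 2.5, 2.12]{PTVV}. Its formation commutes with base change. Since $\chi=1$, there is a universal sheaf ${\mathcal E}$ over $\cZ$. Pulling back the form by its classifying map gives a class
$$\omega\in H^1(\cZ,F^2\hat\Omega^\bullet).$$
By construction, the image of $\omega$ in $H^1(\cZ,\hat\Omega^\bullet)$ is a constant multiple of $\int_{X_t}\Omega_t\wedge{\rm ch}_2({\mathcal E})$.

The de Rham Chern character is the image of the topological one, and topologically ${\mathcal X}\times_S\cZ=X\times\cZ$. The K\"unneth component of ${\rm ch}_2({\mathcal E})$ in $H^3(X)\otimes H^1(Z)$ takes a loop $\gamma$ to the Poincar\'e dual of its tube. Indeed, over a subanalytic loop ${\rm ch}_2$ lifts to the top homology of the three-dimensional support, and its multiplicities there are those of the support cycles. So the image of $\omega$ comes from a constant multiple of the class
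$$\Bigl(\gamma\mapsto\int_{{\rm tube}(\gamma)}\Omega_t\Bigr)\ \in\ {\rm Hom}\bigl(H_1(Z),\O(\Delta)\bigr).$$
This class is pulled back from $J$. Represent the appropriate multiple of it by a cocycle $\varpi$ on a finite good cover of $J$.

On a fine cover, $\omega$ is represented by closed forms $\alpha_\mu\in I\hat\Omega^1$ and functions $f_{\mu\nu}\in I^2\hat\O$ with $\alpha_\mu-\alpha_\nu=df_{\mu\nu}$. By what was just shown, after refining the cover there are formal functions $\hat W_\mu$ with
$$d\hat W_\mu=\alpha_\mu,\qquad \hat W_\mu-\hat W_\nu=f_{\mu\nu}+\varpi_{k(\mu)k(\nu)}.$$
Choose holomorphic $W_\mu$ congruent to $\hat W_\mu$ modulo $I^2$.

At a point $p=[F]$ of $Z$, choose a submanifold $U\subset\P^N\times\Delta$ which is smooth over $\Delta$, contains $\cZ$ near $p$, and has $T_pU_0=T_pZ$. Restrict $W_\mu$ and $I$ to $U$. The derivatives of $W_\mu$ along the fibers lie in $I$ and define a map $T_pZ\to I/{\mathfrak m}_pI$. This map is the value at $p$ of the 2-form underlying $\omega$. Up to a nonzero scalar it is therefore the composite
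$${\rm Ext}^1(F,F)\cong{\rm Ext}^2(F,F)^*\to I/{\mathfrak m}_pI$$
of Serre duality with the dual of the obstruction map. The second map is onto, because ${\rm Ext}^2(F,F)$ is an obstruction space for $\cZ$ over $\Delta$. By Nakayama's lemma $(U,W_\mu)$ is a chart near $p$.

Finally, the d-critical structure of $Z_t$ is defined by the functions $f$ of its Darboux charts \cite[Thm.\ 6.6]{BBJ}. In such a chart the restriction of $\omega$ is represented by $df$, with a suitable sign convention. So $W_\mu|_{U_t}-f$ is locally constant modulo $I^2$. \qed

\bigskip
Keep finitely many of these charts. Add the squares of new variables to their potentials, at least one to each, so that all have the same relative dimension $n$. An {\em isomorphism} of charts is a local biholomorphism over $\Delta$ which is the identity on $\cZ$ and preserves the potentials.

\head{Lemma 2.} {\em {\rm (a)} Charts of the same dimension with $W\equiv W'$ are isomorphic near each common point $p$.

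{\rm (b)} The Jacobian determinant of an automorphism of a chart is $\pm1$ along $\cZ_\red$. If it is $1$ at $p$, the germ of the automorphism is joined to the identity by finitely many holomorphic families of automorphisms.}

\pf Choose coordinates on the fibers, and let $\nabla W$ and $H$ be the gradient and Hessian in these coordinates. Let $\eta=\nabla W^T\Theta\nabla W$, with $\Theta$ a symmetric matrix of functions. Differentiation gives
$$\nabla(W+\sigma\eta)=A_\sigma\nabla W,\qquad A_\sigma(p)=1+2\sigma H\Theta(p).$$
Suppose that $A_\sigma(p)$ is invertible along a path from $\sigma=0$ to $\sigma=1$. The vector field $-(A_\sigma^T)^{-1}\Theta\nabla W$ has coefficients in $I$ and takes $W+\sigma\eta$ to $-\eta$. So its flow $\Psi_\sigma$ is the identity on $\cZ$ and satisfies $(W+\sigma\eta)\circ\Psi_\sigma=W$.

(a) By adding elements of $I$ to the components of $h$, make $h$ invertible at $p$. Write $W'\circ h=W+\eta$ as above. At $p$, the Hessians $H$ and $A_1H$ have the same kernel, the tangent space of the fiber of $\cZ$. Thus $A_1$ is injective on the image of $H$. This image contains the kernel of $A_1=1+2H\Theta$, so $A_1(p)$ is invertible. Choose a path in $\C$ avoiding the zeros of $\det A_\sigma(p)$. Then $h\circ\Psi_1$ is the isomorphism.

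(b) Write the automorphism as $\Phi={\rm id}+b\nabla W$. At a point of $\cZ$, its differential $1+bH$ is the identity on $\ker H$ and is orthogonal for $H$ on the quotient. So its determinant is $\pm1$.

Suppose it is $1$. By the Morse lemma with parameters, $W$ is the sum of $z_1^2+\cdots+z_r^2$ and a function of the other variables, where $r={\rm rank}\,H(p)$. After composing with an element of the connected group $SO(r,\C)$, we may assume that $\Phi$ acts trivially on the quotient by $\ker H(p)$. This means that $HbH=0$ at $p$.

The maps $\Phi_s={\rm id}+sb\nabla W$ are then invertible near $p$. By Taylor's formula, $W\circ\Phi_s=W+\nabla W^T\Theta_s\nabla W$, where $\Theta_s$ is holomorphic in $s$, $\Theta_0=0$, and
$$2\Theta_s=s(b+b^T)+s^2b^THb\quad\mbox{ at }p.$$
Hence $(H\Theta_s)^2=0$ at $p$, and the flows $\Psi_{s,\sigma}$ exist for all $s,\sigma\in[0,1]$. The automorphisms $\Phi_s\circ\Psi_{s,1}$ join the identity to $\Phi\circ\Psi_{1,1}$. For $s=1$ the function $\eta$ is zero, so the $\Psi_{1,\sigma}$ are automorphisms joining the identity to $\Psi_{1,1}$. \qed

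\bigskip
By Lemma 2 the bundles $K_{U/\Delta}^{\otimes2}$ glue to a line bundle $K$ on $\cZ_\red$. It restricts to the virtual canonical bundle of each $Z_t$. Square roots of a line bundle are classified topologically, so the orientation of $Z$ extends uniquely to a square root $K^{1/2}$. This orients every $Z_t$.

Refine the charts so that each carries an identification $K^{1/2}\cong K_{U/\Delta}$ whose square is the given one. Call an isomorphism of charts {\em admissible} if it respects these identifications. Admissible isomorphisms exist in Lemma 2(a), since the sign of an added variable may be changed. Any two differ by an automorphism of determinant $1$.

This gives the following {\em gluing principle}. Suppose that a rule assigns to $(U,W)$ a complex on $U$, compatibly with pullback by submersions over $\Delta$. Suppose also that a fixed shift $F$ of it is perverse and supported on $\cZ$. Then for charts with $W\equiv W'$, the sheaves $F$ glue along admissible isomorphisms, and natural maps between such rules glue as well.

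To see this, consider a family of automorphisms over a contractible base $B$. It induces an automorphism of the pullback of $F$ to $\cZ\times B$. Pullback along $B$ is fully faithful, so all members of the family act on $F$ in the same way. By Lemma 2(b), admissible automorphisms act trivially. The transition maps are therefore independent of choices and satisfy the cocycle condition, and perverse sheaves form a stack. The same argument applies to sheaves on $U\times\C$ supported on $\cZ\times\C$.

On a single fiber, gluing vanishing cycles in this way gives the sheaf $P_t$ of $Z_t$. This is because the transition maps of \cite{BBDJS} between charts of equal dimension are the pullback maps.

\section{Critical Values, Discs, Vanishing Cycles}

The sheaf $P$ is in general very different from the nearby cycles of the $P_t$. In Example 2 it is supported on a curve, and they are supported on points. This section constructs a finite chain of perverse sheaves on $Z$ leading from one to the other. Each records the critical values of $W$ which lie in a disc whose radius is a power of $t$.

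If $s$ is a nonnegative real parameter, let $\psi_s$ denote direct image from $\{s>0\}$ followed by restriction to $\{s=0\}$. For a holomorphic function restricted to its nonnegative real values, and a complex constructible sheaf, this is the usual functor. Two standard facts will be used.

\begin{itemize}
\item[(S)] Let $F$ be a complex on $\R^m\times\{\rho,t,c>0\}$ which is subanalytically constructible up to the boundary. The stalk of $\psi_c\psi_t\psi_\rho F$ at $x$ is the cohomology of $F$ on $B_\e(x)\times\{(\rho,t,c)\}$ for $0<\rho\ll t\ll c\ll\e\ll1$, compatibly with shrinking the closed ball $B_\e(x)$.

\item[(T)] Let $h:Y\to\C$ and $v:Y\to\P^1$ be holomorphic, and fix a compact subset of $h^{-1}(0)$. Apart from finitely many values of $v$, each of its points has a neighborhood in $Y$ homeomorphic to a product $Y'\times{\rm disc}$, with $v$ the second projection and $h$ a function on $Y'$.
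\end{itemize}

For (S), push forward by the distance from $x$ and apply cell decomposition \cite{DM}. For (T), take a Whitney stratification satisfying Thom's condition for $h$ \cite{Hi}, discard the critical values of $v$ on the strata in $h^{-1}(0)$, and apply Thom's isotopy lemmas.

Put
$$D(r)=\{v\in\C:\ |v|\le r,\ v\ne r\}.$$
The constant sheaf on $D(r)$, extended by zero, computes the cohomology of a disc relative to a boundary point. Let $Y$ be a complex space. Let $F$ be a complex on $Y\times\C$ which extends to a constructible complex on $Y\times\P^1$, and let $q$ denote projection along $\C$. Define complexes on $Y$ by
$$F^{\rm in}=\psi_cRq_*(F\otimes\C_{D(c)}),\qquad F^{\rm out}=\psi_cRq_*(F\otimes\C_{D(1/c)}).$$
Both functors commute with proper direct images in $Y$. Both vanish on complexes pulled back from $Y$.

\head{Lemma 3.} {\em $F^{\rm in}=\phi_vF$, and there are distinguished triangles
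$$Rq_!F\to F^{\rm out}\to\psi_{1/v}F[-1],\qquad \psi_{1/v}F[-1]\to F^{\rm out}\to Rq_*F.$$
Both functors commute with perverse cohomology.}

\pf Replace $D$ in the definitions by other subsets of the $v$-plane. The closed disc of radius $c$ gives $F|_{v=0}$, and the point $c$ gives $\psi_vF$. This proves the first claim.

The closed disc of radius $1/c$ gives $Rq_*F$, and the open disc gives $Rq_!F$. One sees this by extending $F$ over $v=\infty$ by direct image, respectively by zero, so that the complementary disc contributes nothing. The point $1/c$ gives $\psi_{1/v}F$. The circle with that point removed gives $\psi_{1/v}F[-1]$, by the Wang triangle. The two triangles follow.

If $F$ is perverse, so is $\psi_{1/v}F[-1]$. By Artin vanishing for the Stein map $q$ \cite[\S10.3]{KS}, $Rq_!F$ lies in perverse degrees $\ge0$ and $Rq_*F$ in degrees $\le0$. So $F^{\rm out}$ is perverse. \qed

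\bigskip
Fix a chart $(U,W)$. A {\em series} $w(t)$ will mean a convergent power series in some $t^{1/m}$. For rational $\alpha$, the {\em open disc} of order $\alpha\ge0$ about $w$ is the set of series $w'$ with $\ord(w'-w)>\alpha$. The {\em closed disc} of order $\alpha>0$ is defined by $\ord(w'-w)\ge\alpha$. Let the symbols
$$\alpha^+,\qquad\alpha^-,\qquad\infty^-$$
stand for the radii $ct^\alpha$, $t^\alpha/c$ and $\rho$ respectively. If $r$ is one of these, define a complex on $U_0$ by
$$E(w,r)=\psi_c\psi_t\psi_\rho\,\C_{\{W-w(t)\in D(r)\}}[n].$$
By (S), its stalk at $x$ is, up to the shift, the cohomology of the pair
\begin{equation}\label{pair}
\bigl(B_\e(x)\cap\{|W_t-w(t)|\le r\},\ \ B_\e(x)\cap\{W_t-w(t)=r\}\bigr).
\end{equation}

For $\alpha>0$, make a base change so that $w$ and $t^\alpha$ are holomorphic, and put
$$V=\{W=w(t)+t^\alpha v\}\subset U\times\C,\qquad G(w,\alpha)=\phi_t\,\C_V[n+1].$$
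This does not depend on the base change, since it can be computed over $t\ge0$. As $V$ is a hypersurface, $G(w,\alpha)$ is perverse on $U_0\times\C$, and it extends over $v=\infty$. It is supported on $Z\times\C$, because $V\to\Delta$ is a submersion wherever $\nabla W\ne0$. Replacing $w$ by $w+t^\alpha u(t)$ is a change of the coordinate $v$, and translates $G$ by $u(0)$.

\head{Lemma 4.} {\em There are natural isomorphisms
\begin{itemize}
\item[(a)] $E(w,0^+)\cong\phi_{W_0-w(0)}\C_{U_0}[n]$;
\item[(b)] $E(w,\alpha^+)\cong G(w,\alpha)^{\rm in}$ and $E(w,\alpha^-)\cong G(w,\alpha)^{\rm out}$, for $0<\alpha<\infty$;
\item[(c)] $E(w,\infty^-)\cong\psi_t\,\phi_{W-w}\C_U[n]$, after a base change making $w$ holomorphic.
\end{itemize}
In particular, each $E(w,r)$ is perverse and supported on $Z$.}

\pf (a) For small $c$, the map $(W-w,t)$ is a submersion at the points where $t=0$ and $|W-w|=c$. So $\psi_t$ is restriction to $t=0$. Then $\psi_c$ gives vanishing cycles, as in Lemma 3.

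(b) Over $t>0$ the projection $V\to U$ is an isomorphism. Proper base change gives
$$E(w,\alpha^\pm)=\psi_cRq_*\psi_t(\C_V\otimes\C_{D(c^{\pm1})})[n].$$
Apply (T) to the closure of $V$ in $U\times\P^1$, with $h=t$. For small $c$ the circle $|v|=c^{\pm1}$ contains none of the exceptional values. Hence $\psi_t$ commutes with tensoring by $\C_{D(c^{\pm1})}$. So the two complexes are $(\psi_t\C_V[n])^{\rm in}$ and $(\psi_t\C_V[n])^{\rm out}$. The map $\psi_t\C_V[n]\to G(w,\alpha)$ has fiber $\C_{V_0}[n]$. This is pulled back from $U_0$, and so is killed by both functors.

(c) Apply (T) with $h=W-w$ and $v=t$. It shows that for small $t>0$, applying $\psi_\rho$ gives the restriction of $\phi_{W-w}\C_U[n]$. \qed

\bigskip
For the next two lemmas, choose coordinates on $U$ and compact boxes $Q'\subset Q$ in $U_0$, with $Q'$ in the interior of $Q$. Statements about sheaves are made over the interior of $Q'$. All the sets which occur are globally subanalytic, so that \cite{DM} applies.

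\head{Lemma 5.} {\em For each $w$ there is a finite set $\Sigma(w)\subset\Q_{>0}$ with the following property. If $0\le\alpha<\alpha'\le\infty$ and $\Sigma(w)$ misses the open interval $(\alpha,\alpha')$, then $E(w,\alpha^+)$ and $E(w,\alpha'^-)$ are naturally isomorphic.}

\pf Consider the function $|W_t-w(t)|$ on $B_\e(x)$, together with the subset on which $W_t-w(t)$ is real and nonnegative. Apply Hardt's triviality theorem, with $(x,\e,t)$ as parameters. It gives finitely many subanalytic functions $r_k(x,\e,t)$ such that the function is a trivial fibration, compatibly with the subset, over any interval containing none of the $r_k$.

For fixed $(x,\e)$, each $r_k$ which is defined for small $t$ is either zero or asymptotic to $At^\gamma$ with $A\ne0$ and $\gamma\in\Q$. Only finitely many exponents $\gamma$ occur as $(x,\e)$ varies \cite[Prop.\ 5.2]{Mi}. Let $\Sigma(w)$ be the set of positive ones.

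Let $r>r'$ be the radii denoted by $\alpha^+$ and $\alpha'^-$. The set $\{|v|\le r\}-[r',r]$ is open in $D(r)$ and contains $D(r')$ as a closed subset. Using it in place of $D(r)$ defines a complex $E'$ with natural maps
$$E(w,\alpha^+)\leftarrow E'\to E(w,\alpha'^-).$$
Let $\rho\ll t\ll c\ll\e$. Then $r_k>r$ if $\gamma\le\alpha$, and $r_k<r'$ if $\gamma\ge\alpha'$. So the fibration is trivial over $[r',r]$. It follows that the inverse image of the larger disc deformation retracts onto that of the smaller. Likewise the inverse image of the segment $[r',r]$ deformation retracts onto that of either endpoint. By (S), both maps are isomorphisms on stalks. \qed

\head{Lemma 6.} {\em There are a finite set $\cW$ of series and a constant $\ell$ such that
\begin{equation}\label{grad}
\min_{w'\in\cW}|W(y,t)-w'(t)|\le\ell\,|\nabla W(y,t)|
\end{equation}
for all $y\in Q$ and all small $t>0$. Moreover:
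\begin{itemize}
\item[(a)] if the open disc of order $\alpha$ about $w$ misses $\cW$, then $E(w,\alpha^+)=0$;
\item[(b)] if the closed disc of order $\alpha$ about $w$ misses $\cW$, then $G(w,\alpha)$ is pulled back from $U_0$, and so $E(w,\alpha^-)=0$.
\end{itemize}}

\pf The set of local minima of $|\nabla W_t|$ on $Q$ is subanalytic, and $|\nabla W_t|$ is constant on each of its connected components. By cell decomposition there are finitely many subanalytic arcs $y_k(t)$ which meet every such component for small $t>0$. These arcs are given by convergent Puiseux series. Let $\cW$ consist of the series $W(y_k(t),t)$.

Given $(y,t)$, put $\delta=|\nabla W(y,t)|$. The connected component of $y$ in the compact set $Q\cap\{|\nabla W_t|\le\delta\}$ contains a local minimum, and hence some $y_k(t)$. In a bounded subanalytic family of compact sets, two points of one connected component are joined within it by a path whose length is at most a uniform constant $\ell$ \cite{Te}. Integrating $dW_t$ along such a path gives (\ref{grad}).

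(a) By (\ref{grad}) there is $A>0$ such that $|\nabla W|\ge At^\alpha$ wherever $|W-w|\le ct^\alpha$, for all small $c$ and $t$. Contract the disc of radius $r=ct^\alpha$ linearly to its boundary point $r$. Lift the contraction by the vector field $\overline{\nabla W}/|\nabla W|^2$. Points move a distance at most $2c/A$, which is less than $\e/2$. So the inclusion of the pair (\ref{pair}) of radius $\e/2$ in the pair of radius $\e$ is zero on cohomology. By (S) it is also an isomorphism on cohomology. Hence the stalk vanishes.

(b) Now (\ref{grad}) gives $|\nabla W|\ge At^{\alpha''}$ on $V$ for some $\alpha''<\alpha$, as long as $v$ is bounded. Lift translations of $v$ to $V\cap\{t>0\}$ by the vector field
$$\partial_v+t^\alpha\,\overline{\nabla W}/|\nabla W|^2.$$
The displacement in $U$ is $O(t^{\alpha-\alpha''})$. So the lifts extend continuously to $t=0$, where they are translations. Thus $V\cap\{t\ge0\}$ is locally a product in the $v$ direction. The cohomology sheaves of $G$ are then locally constant on the lines $\{x\}\times\C$, which means that $G$ is a pullback \cite[Prop.\ 2.7.8]{KS}. \qed

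\section{Counting Curves in a Family}

The sheaves $E$ change on passing from a closed disc to the open discs inside it. It remains to show that the numbers (\ref{euler}) do not. Because of the periods, the coordinate $v$ is defined only locally on $J$ and up to translation. So the comparison has to be made by a local formula.

Integrals below are taken with respect to the compactly supported Euler characteristic. Let $Y\subset J$ be open. Let $g$ be a function on $Y\times\C$ which is subanalytically constructible on $Y\times\P^1$. For $z\in Y$ and $(\xi,\zeta)\in[-\infty,\infty)\times\R$, put
$$g^+(z,\xi,\zeta)=\lim_{\e\to0}\ \lim_{\xi'\downarrow\xi}\ \int_{B_\e(z)}g(\,\cdot\,,\xi'+\sqrt{-1}\,\zeta),$$
$$Tg(z)=-\int_{[-\infty,\infty)\times\R}g^+(z,\cdot,\cdot).$$
These functions are constructible. The operator $T$ is linear, local on $Y$, and invariant under translation of $v$.

\head{Lemma 7.} {\em {\rm (a)} If $g$ does not depend on $v$, then $Tg=0$.

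{\rm (b)} If $g$ is supported over a compact subset of $Y$, then $\int_YTg=0$.

{\rm (c)} If $g$ is the stalkwise Euler characteristic of a complex $F$ as in Lemma 3, then
$$Tg(z)=\sum_{u\in\C}\chi(\phi_{v-u}F)_z-\chi(F^{\rm out})_z.$$}

\pf A half-open interval has Euler characteristic zero. This proves (a).

For (b), put $h(v)=\int_Yg(\,\cdot\,,v)$. Nearby cycles commute with proper direct image, so $\int_Yg^+$ is the limit of $h$ from the right. On each horizontal line this is a finite combination of characteristic functions of intervals $[\xi_1,\xi_2)$. Now apply Fubini's theorem.

In (c), $g-g^+$ takes the value $\chi(\phi_{v-u}F)_z$ at $(z,u)$. This is zero for all but finitely many $u$, so the sum is $\int_\C(g-g^+)$. By Lemma 3, $\chi(F^{\rm out})_z=\int_\C g-\chi(\psi_{1/v}F)_z$. On the line $\xi=-\infty$ the function $g^+$ is the constant $\chi(\psi_{1/v}F)_z$. That line has Euler characteristic $-1$, and (c) follows. \qed

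\head{Theorem.} {\em Let $X_t$ be a smooth projective family of Calabi-Yau threefolds over a smooth curve, and let $Z$ be any connected component of $M(X_0)$, with any orientation. Let $Z_t\subset M(X_t)$ consist of the sheaves which approach $Z$, with the induced orientation. Then for all $i,j$ and all sufficiently small $t$,
$$e^{i,j}(Z_t)=e^{i,j}(Z).$$}

\pf Choose finitely many charts as in Section 1 such that the interiors of their boxes $Q'$ cover $Z$. Over $J_k$ use the potentials $W_\mu-\varpi_{k(\mu)k}$. These are congruent to one another there. So the gluing principle gives perverse sheaves $E_k(w,r)$ on $(a\pi)^{-1}J_k$ and $G_k(w,\alpha)$ on $(a\pi)^{-1}J_k\times\C$. The isomorphisms of Lemmas 4 and 5 are natural, so they hold for the glued sheaves. Over $J_k\cap J_l$, the sheaves with index $k$ and series $w$ are those with index $l$ and series $w-\varpi_{kl}$.

Let $\cW$ be the union of the sets given by Lemma 6 for all these potentials. After a base change its elements are holomorphic. Choose rational numbers
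$$0=\alpha_0<\alpha_1<\cdots<\alpha_m$$
which include the sets $\Sigma(w)$, for $w\in\cW$ and for all the potentials, and the orders of the nonzero differences of elements of $\cW$. Put $\alpha_{m+1}=\infty$.

Write $[F]$ for the stalkwise Euler characteristic of $\cH F$. For a sheaf on a product with $\C$, the functor $\cH$ is formed with $\pi\times{\rm id}$ and $a\times{\rm id}$. By Lemma 3, $\cH$ commutes with ``in'' and ``out''. By Lemmas 3 and 4, $[E_k(w,\alpha^\pm)]$ depends only on the open or closed disc in question. Define functions on $J_k$ by
$$N_{\alpha^+}=\sum_{\rm open\ discs}[E_k(w,\alpha^+)],\qquad
N_{\alpha^-}=\sum_{\rm closed\ discs}[E_k(w,\alpha^-)],$$
where one $w$ is taken from each disc of order $\alpha$. By Lemma 6 only the discs which meet $\cW$ contribute. Translation by $\varpi_{kl}$ permutes the discs, so these are constructible functions on all of $J$. Also put $N_{\infty^-}=\sum_{w\in\cW}[E_k(w,\infty^-)]$ on $J_k$.

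\medskip\noindent
{\em The start of the chain.} By Lemma 4(a), the direct sum of the $E_k(w,0^+)$ over the open discs of order $0$ is $P$. So by (\ref{euler}),
$$\int_JN_{0^+}=e^{i,j}(Z).$$

\medskip\noindent
{\em Between two orders.} Two elements of $\cW$ lie in the same open disc of order $\alpha_s$ if and only if they lie in the same closed disc of order $\alpha_{s+1}$. For $s=m$, read this as saying that they are equal. Lemma 5 now gives
$$N_{\alpha_s^+}=N_{\alpha_{s+1}^-}\qquad(0\le s\le m).$$

\medskip\noindent
{\em Across an order $\alpha=\alpha_s>0$.} The open discs of order $\alpha$ inside the closed disc about $w$ are those about $w+ut^\alpha$, $u\in\C$. Their sheaves are $\phi_{v-u}G_k(w,\alpha)$. By Lemmas 4(b) and 7(c),
$$N_{\alpha^+}-N_{\alpha^-}=\sum_{\rm closed\ discs}T[G_k(w,\alpha)]\quad\mbox{ on }J_k.$$
Triangulate $J$ subanalytically so that each closed simplex $\sigma$ lies in some $J_k$. Write $1=\sum m_\sigma1_\sigma$ with integers $m_\sigma$. For $\sigma\subset J_k$, put
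$$h_\sigma=\sum_{\rm closed\ discs}T\bigl(1_\sigma\,[G_k(w,\alpha)]\bigr).$$
This is a finite sum by Lemmas 6(b) and 7(a), and it is supported on $\sigma$. Since $T$ is local and translation invariant, $h_\sigma$ can be computed near a point $z$ with any index $l$ such that $z\in J_l$. Therefore $N_{\alpha^+}-N_{\alpha^-}=\sum m_\sigma h_\sigma$. Each $h_\sigma$ has integral zero by Lemma 7(b), so
$$\int_JN_{\alpha^+}=\int_JN_{\alpha^-}.$$

\medskip\noindent
{\em The end of the chain.} Shrink $\Delta$ so that the elements of $\cW$ take distinct values at each $t\ne0$, and so that no component of $\cZ_\red$ lies in a fiber over $t\ne0$. By (\ref{grad}), $\prod_{w\in\cW}(W-w)$ vanishes on $\cZ\cap\{t>0\}$ in each chart. Near $Z$ it therefore vanishes on every component not contained in $t=0$. Since $\cZ\to\Delta$ is proper, after a further shrinking every point of $\cZ-Z$ has a neighborhood in $\cZ_\red$ on which $W=w(t)$ for exactly one $w\in\cW$. The function $W-w$ so obtained does not depend on $k$. Hence the sheaves
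$$\bigoplus_{w\in\cW}\phi_{W-w}\C_U[n+1]$$
glue to a perverse sheaf $\cP$ on $\cZ-Z$, whose extension by zero is constructible on $\cZ$. By (T), $\cP|_{Z_t}[-1]=P_t$ for small $t\ne0$. By Lemma 4(c), $N_{\infty^-}=[\psi_t\cP[-1]]$.

Form $\cH\cP$ on the family of intermediate Jacobians, using the relative maps $\pi$ and $a$. The functor $\psi_t[-1]$ commutes with $\cH$. So does restriction to the fiber over a small $t\ne0$ followed by the shift $[-1]$. Indeed, by properness such a fiber is transverse to Whitney stratifications of the finitely many complexes involved. Since the family of Jacobians is proper over $\Delta$,
$$\int_JN_{\infty^-}=\chi\bigl(J,\psi_t\cH\cP[-1]\bigr)=\chi\bigl(J(X_t),\cH P_t\bigr)=e^{i,j}(Z_t).$$
The four steps together prove the theorem. \qed

\head{Corollary 1.} {\em If $e^{i,j}(Z)\ne0$, then on every nearby $X_t$ the cycles approaching $\pi(Z)$ include a family of dimension at least $|j|$. If $Z_t$ is finite, then the number of its points, counted with multiplicity, is $e^{0,0}(Z)$, and all the other $e^{i,j}(Z)$ vanish.}

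\pf A perverse sheaf on a projective variety of dimension $d$ has cohomology only in degrees $|j|\le d$. At an isolated point of $Z_t$, the rank of $P_t$ is the Milnor number of the potential, which is the length of $Z_t$ there. \qed

\bigskip
By Example 1, this contains the theorem of \cite{K1}. It also applies to the lines on the Fermat quintic, which form fifty nonreduced curves meeting at 375 points \cite{K1}. For general $\lambda$, the cohomology of $P\otimes L_\lambda$ on that scheme lies in degree zero and has dimension 2875.

For a class $\beta\in H_2(X,{\mathbb Z})$, Maulik and Toda define $n_{g,\beta}$ by
$$\sum_i\chi\bigl(\pH^iR\pi_*P\bigr)y^i=\sum_{g\ge0}n_{g,\beta}\,(y^{1/2}+y^{-1/2})^{2g},$$
where $P$ is taken on the sheaves of class $\beta$. They use a {\em Calabi-Yau orientation}. Such an orientation is trivial on each reduced fiber of $\pi$, and this is the only property needed here. Its existence is a conjecture of \cite{MT}.

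\head{Corollary 2.} {\em In a smooth projective family of Calabi-Yau threefolds, the integers $n_{g,\beta}$ formed with an orientation which varies with the family are locally constant. If each fiber has a Calabi-Yau orientation in the class $\beta$, then the Maulik-Toda invariants $n_{g,\beta}$ are locally constant.}

\pf It is enough to treat families over smooth curves. The first statement follows from the theorem and (\ref{sum}), by summing over the components of class $\beta$.

Two orientations which are trivial on the fibers of $\pi$ differ by a local system of order two which is trivial on those fibers. This local system comes from the Stein factorization of $\pi$, so it does not change $\chi(\pH^iR\pi_*P)$, as observed in \cite{MT}. It remains to prove the following. If $K$ is trivial on every fiber of $\pi$, and $K^{1/2}$ is trivial on the fibers over $t=0$, then $K^{1/2}$ is trivial on the fibers over small $t$.

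Suppose not. The set of cycles over which $K^{1/2}$ is nontrivial is constructible. So there is a holomorphic arc of cycles $C_s$, with $C_0$ on $X_0$, which lies in this set for $s\ne0$. After a base change in $s$, there is a flat projective family $Y_s$ with reduced total space, mapping to $\cZ_\red$, such that for $s\ne0$ the fiber $Y_s$ is a connected component of $\pi^{-1}(C_s)_\red$ on which $K^{1/2}$ is nontrivial. We may also assume that each component of the normalization of the total space has connected fibers.

The direct image of $K$ on the $s$-disc has rank one. So $K$ has a section $\kappa$ with no zeros for small $s\ne0$. On a component of the normalization, the divisor of $\kappa$ is supported on the central fiber and is numerically trivial there. By Zariski's lemma it is a rational multiple $d\cdot{\rm div}(s)$. After another base change, each $d$ is an integer.

Let $\tau$ be a continuous trivialization of $K^{1/2}$ near $\pi^{-1}(C_0)$ which is holomorphic on that fiber. On each component, $s^{-d}\kappa/\tau^2$ converges uniformly to a nonzero constant as $s\to0$, because the central fiber is compact and connected. Since $Y_s$ is connected, $d$ and this constant are the same for all components. So for small $s\ne0$ the function $\kappa/\tau^2$ has a continuous square root on $Y_s$. Its product with $\tau$ is a continuous section of $K^{1/2}$ with square $\kappa$. Such a section is a holomorphic trivialization, which is a contradiction. \qed

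\bigskip
Compactness of the moduli space cannot be dropped. On the total space of a rank two bundle over a curve, where the moduli space need not be compact, Xing \cite{X} finds Maulik-Toda invariants which change sign as the bundle specializes.

\end{document}
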